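# Filtering the Kac–Weisfeiler conjectures

Claude

*Autonomous unpublished manuscript*

**Contents**

1. Introduction
2. Filtered modules in the language of reduced enveloping algebras
3. The second conjecture for linear Lie algebras
4. The first conjecture for Lie algebras of small dimension
5. Application: associative algebras
6. References

**Abstract.** The two conjectures of Kac and Weisfeiler predict the dimensions of simple modules over a restricted Lie algebra in characteristic $p$. The second is a theorem of Premet for standard reductive groups, and it has been asked whether it holds for arbitrary algebraic groups. We prove that it holds for every restricted subalgebra of $\mathfrak{gl}_n$ if and only if $p>n$, and that in each characteristic it fails for a three-dimensional algebraic group. For $p>3$ we prove the first conjecture for all restricted Lie algebras of dimension less than $p^2-2$. The main steps filter an algebra or a module and read the answer off the associated graded object. As an application, we prove both conjectures for all finite-dimensional associative algebras, with no restriction on $p$.

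## 1. Introduction

The orbit method suggests that the size of a representation is controlled by the coadjoint orbit attached to it. In positive characteristic this becomes a precise prediction about dimensions, which is well understood for reductive groups. Our aim is to find out how far it extends to other Lie algebras.

Our use of filtrations has a parallel in the treatment of filtered objects by Gwilliam and Pavlov [Fil]: on complete filtered objects, the associated graded functor respects tensor products and detects equivalences. We need only the elementary case of filtrations that are bounded below. It turns questions about simplicity, tensor decompositions, and polynomial identities into questions about commutative algebras.

### The classical conjectures

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\mathfrak g$ be a finite-dimensional restricted Lie algebra over $k$.

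**Definition 1.1.** For $\chi\in\mathfrak g^*$, the *reduced enveloping algebra* $U_\chi(\mathfrak g)$ is the quotient of $U(\mathfrak g)$ by the central elements $x^p-x^{[p]}-\chi(x)^p$.

Every simple $\mathfrak g$-module is a $U_\chi(\mathfrak g)$-module for a unique $\chi$, called its *$p$-character*.

**Definition 1.2.** Let $d(\chi)$ be half the rank of the form $B_\chi(x,y)=\chi([x,y])$, and let $d(\mathfrak g)=\max_\chi d(\chi)$. Let $M(\mathfrak g)$ be the largest dimension of a simple $\mathfrak g$-module.

The *first conjecture* of [KW] asserts that $M(\mathfrak g)=p^{d(\mathfrak g)}$. The *second conjecture* asserts that $p^{d(\chi)}$ divides the dimension of every $U_\chi(\mathfrak g)$-module. It was formulated for simple groups. The question whether it extends to the Lie algebra of any linear algebraic group is usually attributed to Kac; see the discussion in [Assoc].

**Definition 1.3.** We call $\chi$ *sharp* if $p^{d(\chi)}$ divides the dimension of every $U_\chi(\mathfrak g)$-module and some such module has dimension exactly $p^{d(\chi)}$.

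### Overview of the paper and its main results

Our first result determines the range of validity of the second conjecture.

**Theorem 1.4.**

1. If $p>n$, then for every restricted subalgebra $\mathfrak g\subset\mathfrak{gl}_n(k)$, every $\chi\in\mathfrak g^*$ is sharp.
2. If $p\le n$, the second conjecture fails for some restricted subalgebra of $\mathfrak{gl}_n(k)$.
3. For every $p$, it fails for the Lie algebra of a connected three-dimensional subgroup of $\mathrm{GL}_{p+1}$.

In particular, the second conjecture holds for every closed subgroup of $\mathrm{GL}_n$ as soon as $p>n$.

For the first conjecture, the dimension of $\mathfrak g$ gives a better bound.

**Theorem 1.5.** Let $p>3$. If the first conjecture fails for $\mathfrak g$, then $\mathfrak g$ has a subquotient $S\otimes O_m$ of dimension at least $p^2-2$, where $S$ is simple of Cartan or Melikyan type. Hence the conjecture holds whenever $\dim\mathfrak g<p^2-2$.

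This covers all restricted subalgebras of $\mathfrak{gl}_n$ for $p>\max(n,3)$, and all those of $E_8$ for $p\ge17$.

For an important class of examples, no bound on $p$ is needed.

**Theorem 1.6.** Let $A$ be a finite-dimensional unital associative algebra, with the commutator bracket and $x^{[p]}=x^p$. Then every $\chi\in A^*$ is sharp, and $M(A)=p^{d(A)}$.

**Remark 1.7.** We do not settle the first conjecture in general. Theorem 1.5 leaves open the algebras with a subquotient of the stated form, as well as the characteristics $2$ and $3$.

In §2 we develop three reduction steps, each verified on an associated graded object. We prove Theorem 1.4 in §3, Theorem 1.5 in §4, and Theorem 1.6 in §5. These three sections can be read in any order.

### Notation

All Lie algebras are finite-dimensional over $k$. We write $O_m=k[t_1,\dots,t_m]/(t_1^p,\dots,t_m^p)$. For a subspace $\mathfrak a\subset\mathfrak g$, the symbol $\mathfrak a^\perp$ denotes its orthogonal for $B_\chi$.

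A Lie algebra is *restrictable* if $(\operatorname{ad}x)^p$ is inner for all $x$. By a theorem of Jacobson, this is equivalent to the existence of a $p$-map. Quotients of restrictable algebras are restrictable, and $M(\mathfrak g)$ and $d(\mathfrak g)$ do not depend on the $p$-map.

For $p>3$, the *Witt algebra* $W$ has basis $e_{-1},\dots,e_{p-2}$, with $[e_i,e_j]=(j-i)e_{i+j}$ and $e_i=0$ outside this range. Its $p$-map fixes $e_0$ and kills the other $e_i$. It is simple, and all its derivations are inner.

We use three published results throughout.

* **(Z)** For any $\mathfrak g$, the number $M(\mathfrak g)$ is a power of $p$ (Zassenhaus [Zas]).
* **(PS)** For restricted $\mathfrak g$, we have $M(\mathfrak g)\ge p^{d(\mathfrak g)}$ (Premet and Skryabin [Assoc]).
* **(P)** Let $G$ be connected reductive with simply connected derived group. Suppose that $p$ is good for $G$ and that $\operatorname{Lie}G$ has a nondegenerate invariant form. Then every $\chi\in(\operatorname{Lie}G)^*$ is sharp. Divisibility is due to Premet [Div], and existence to Premet and Topley [Hum].

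The hypotheses of (P) hold for $\mathrm{GL}_n$ in all characteristics, and for simply connected semisimple groups in very good characteristic.

### Relation to other work

Martin, Stewart, and Topley [Large] prove the first conjecture for restricted subalgebras of $\mathfrak{gl}_n$ when $p>p_0(n)$. Their bound comes from the Lefschetz principle and is not explicit. An appendix by Tikaradze gives another argument in large characteristic. Premet and Skryabin [Assoc] prove the conjecture when some $\chi$ has toral stabilizer, and Topley [NonRes] shows that it can fail without restrictedness.

For the second conjecture, the solvable case is governed by the theory in [KW] and [Mod]. Chaffe and Topley [Curr] obtain lower bounds for truncated current algebras and homogeneous $p$-characters. We know of no earlier proof for arbitrary algebraic groups, even for $p\gg0$.

Several of our tools are old. Reduction along abelian and Heisenberg ideals is Mackey's method, in the algebraic form developed by Blattner, Dixmier, and Duflo (see [Env]). A version of Proposition 2.3 appears in Chapter 5 of [Mod]. The modules over $W$ were classified by Chang [Witt]. Our counterexamples use the familiar difference between eigenvalues and $p$-characters. The argument in §5 is modeled on the character theory of algebra groups, as in Halasi [Alg].

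What we add is that these reductions close up within the classes of Theorems 1.4 and 1.6, and that Proposition 2.7 removes the ideals $S\otimes O_m$ with $S$ classical.

## 2. Filtered modules in the language of reduced enveloping algebras

### Complete filtered objects

A *filtration* on a vector space $X$ will be an exhaustive increasing sequence of subspaces $F_iX$, with $F_iX=0$ for $i<0$. Such a sequence is complete in the sense of [Fil]. Since $\operatorname{Gr}$ is monoidal, filtered algebras, ideals, and modules pass to graded ones.

**Lemma 2.1.** A filtered space $X$ with $\operatorname{Gr}X=0$ is zero. A filtered map $f$ with $\operatorname{Gr}f$ invertible is invertible.

*Proof.* Both claims hold on $F_i$ by induction on $i$. ∎

### Induced modules

Let $\mathfrak q\subset\mathfrak g$ be a restricted subalgebra, and let $x_1,\dots,x_c$ be a basis of a complement. For a $U_\chi(\mathfrak q)$-module $N$, the induced module is
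$$\operatorname{Ind}N=U_\chi(\mathfrak g)\otimes_{U_\chi(\mathfrak q)}N=\bigoplus_{0\le\alpha_i<p}x^\alpha N .$$
We filter it by $|\alpha|$, so that $\operatorname{Gr}\operatorname{Ind}N=O_c\otimes N$. Every simple $U_\chi(\mathfrak g)$-module is a quotient of $\operatorname{Ind}N$ for some simple $N$.

**Lemma 2.2.** Let $N$ be simple. Suppose that $a_1,\dots,a_c\in U(\mathfrak g)$ lower the filtration by one and act on $O_c\otimes N$ as $\partial_i\otimes u_i$, with each $u_i$ invertible. Then $\operatorname{Ind}N$ is simple.

*Proof.* Let $X$ be a nonzero submodule. By Lemma 2.1, $\operatorname{Gr}X\ne0$, and this space is stable under the operators $\partial_i\otimes u_i$. No nonzero homogeneous element of positive degree is killed by all of them. Hence $\operatorname{Gr}_0X=X\cap N$ is nonzero. Thus $X$ contains $N$, which generates $\operatorname{Ind}N$. ∎

**Proposition 2.3.** Let $\mathfrak a\subset\mathfrak q$ be an ideal of $\mathfrak g$ that acts on a simple $U_\chi(\mathfrak q)$-module $N$ by a character $\lambda$. If $\mathfrak q=\{x\in\mathfrak g:\lambda([x,\mathfrak a])=0\}$, then $\operatorname{Ind}N$ is simple.

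*Proof.* For $a\in\mathfrak a$ we have
$$a\,x^\alpha=\sum_{\beta\le\alpha}\binom\alpha\beta x^{\alpha-\beta}a_\beta,$$
where $a_\beta\in\mathfrak a$ is an iterated bracket of $a$ with $|\beta|$ of the $x_j$. Hence $a-\lambda(a)$ lowers the filtration, and it acts on $O_c\otimes N$ as $\sum_j\lambda([a,x_j])\partial_j$. By hypothesis, every linear combination of the $\partial_j$ arises in this way. Apply Lemma 2.2. ∎

We record three simple facts for later use.

**Lemma 2.4.**

1. If $\mathfrak a\subset\mathfrak a^\perp$ and $\mathfrak a^\perp$ has codimension $c$, then the rank of $B_\chi$ exceeds its rank on $\mathfrak a^\perp$ by $2c$.
2. A restricted ideal $\mathfrak k\subset\ker\chi$ with nilpotent $p$-map kills every simple $U_\chi(\mathfrak g)$-module.
3. If $\mathfrak g$ is restrictable with center $\mathfrak z$, then $M(\mathfrak g)\le p^{\lfloor\dim(\mathfrak g/\mathfrak z)/2\rfloor}$.

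*Proof.* For (1), note that $\mathfrak a^\perp$ contains the radical of $B_\chi$ and is coisotropic modulo this radical.

For (2), the elements of $\mathfrak k$ act nilpotently. By Engel's theorem their common kernel is nonzero, and it is a submodule.

For (3), the endomorphism algebra of a simple module is spanned by $p^{\dim(\mathfrak g/\mathfrak z)}$ monomials. Now apply (Z). ∎

### Heisenberg ideals

Let $p>2$. Suppose that $\mathfrak g=\mathfrak c\oplus E$, where $\mathfrak c$ is a subalgebra with $[\mathfrak c,E]\subset E$. Suppose also that $z\in\mathfrak c$ is central in $\mathfrak g$, and that $[v,w]=\omega(v,w)z$ for a symplectic form $\omega$ on $E$. Write $\dim E=2m$, and let $\mathcal A$ be the Weyl algebra of $(E,\omega)$. Its simple modules have dimension $p^m$.

**Proposition 2.5.** There is an isomorphism
$$\mathcal A\otimes U(\mathfrak c)/(z-1)\cong U(\mathfrak g)/(z-1).$$
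Thus the simple $\mathfrak g$-modules with $z=1$ are the products $F\otimes N$, where $F$ is a simple $\mathcal A$-module and $N$ is a simple $\mathfrak c$-module with $z=1$.

*Proof.* The elements $vw+wv$ span a Lie subalgebra of $\mathcal A$, which the adjoint action identifies with $\mathfrak{sp}(E)$. We obtain a Lie homomorphism $Q\colon\mathfrak c\to\mathcal A$ with $[Q(x),v]=[x,v]$ for $v\in E$.

The element $x-Q(x)$ commutes with $\mathcal A$, and
$$[x-Q(x),\,y-Q(y)]=[x,y]-Q([x,y]).$$
So $x\mapsto x-Q(x)$ defines a homomorphism from the left side to the right side.

Filter both sides by the degree in $\mathfrak c$, with $\mathcal A$ in degree zero. By the Poincaré–Birkhoff–Witt theorem, the associated graded map is bijective. Apply Lemma 2.1. ∎

**Lemma 2.6.** Suppose in addition that $\mathfrak g$ is restricted, that $\mathfrak c$ is a restricted subalgebra, and that the $p$-map vanishes on $E\oplus kz$. Let $\chi(E)=0$ and $\chi(z)=1$. Then the simple $U_\chi(\mathfrak g)$-modules are the products $F\otimes N$, where every $v^p$ acts on $F$ as zero and $N$ is a simple $U_\chi(\mathfrak c)$-module.

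*Proof.* The element $z$ acts as $1$ on any simple module with this $p$-character. The condition on $F$ is the condition $\chi(E)=0$.

Since $x\in\mathfrak c$ acts as $Q(x)\otimes1+1\otimes x$, it remains to show that $F$ is a restricted $\mathfrak{sp}(E)$-module. The map $y\mapsto y^p-y^{[p]}$ from $\mathfrak{sp}(E)$ to $\operatorname{End}F$ is $p$-semilinear. It vanishes on the elements $v^2$, and these span $\mathfrak{sp}(E)$. ∎

### Triangular decompositions

The next result bounds all simple modules, using only those induced from one subalgebra.

**Proposition 2.7.** Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak g_0\oplus\mathfrak n_+$ be a direct sum of subalgebras with $[\mathfrak g_0,\mathfrak n_+]\subset\mathfrak n_+$. Assume that

1. $\mathfrak n_-$ has a basis $y_1,\dots,y_s$ with $(\operatorname{ad}y_i)^p=0$;
2. the $\operatorname{Aut}(\mathfrak g)$-translates of $(\mathfrak g/\mathfrak n_+)^*$ have dense union in $\mathfrak g^*$.

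Then $M(\mathfrak g)\le p^sM(\mathfrak g_0)$.

*Proof.* Put $D=p^sM(\mathfrak g_0)$. Let $T\subset U(\mathfrak g)$ be the intersection of the annihilators of all modules of dimension at most $D$. This ideal is stable under $\operatorname{Aut}(\mathfrak g)$.

We claim that $T\subset U(\mathfrak g)\mathfrak n_+$. Let $u\notin U(\mathfrak g)\mathfrak n_+$, and write
$$u\equiv\sum_\gamma y^\gamma u_\gamma \pmod{U(\mathfrak g)\mathfrak n_+},\qquad u_\gamma\in U(\mathfrak g_0).$$
The elements $y_i^p$ are central by (1). For $b\in k^s$ and a simple $\mathfrak g_0$-module $N$, form the quotient of $U(\mathfrak g)\otimes_{U(\mathfrak g_0+\mathfrak n_+)}N$ by the relations $y_i^p=b_i$. It has dimension $p^s\dim N\le D$. In this module,
$$u(1\otimes v)=\sum_{0\le\alpha_i<p}y^\alpha\otimes\Big(\sum_\beta b^\beta u_{\alpha+p\beta}\Big)v .$$
Choose $b$ so that one of the inner sums is nonzero. The algebra $U(\mathfrak g_0)$ is a domain that is finite over a finitely generated central subalgebra, so it is semiprimitive. Hence that inner sum acts nontrivially on some $N$. Thus $u\notin T$, which proves the claim.

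For the Poincaré–Birkhoff–Witt filtration, we conclude that $\operatorname{Gr}T\subset S(\mathfrak g)\mathfrak n_+$. So $\operatorname{Gr}T$ vanishes on $(\mathfrak g/\mathfrak n_+)^*$ and on all its translates. By (2), $\operatorname{Gr}T=0$, and Lemma 2.1 gives $T=0$.

By the Amitsur–Levitzki theorem, $U(\mathfrak g)$ then satisfies the standard identity of degree $2D$. A matrix algebra of size greater than $D$ does not satisfy this identity, so it is not a quotient of $U(\mathfrak g)$. ∎

## 3. The second conjecture for linear Lie algebras

We first prove Theorem 1.4(1), and then give the counterexamples. Let $\mathfrak g\subset\mathfrak{gl}(V)$ be restricted, with $\dim V<p$. If $p=2$, then $\mathfrak g$ is abelian and there is nothing to prove, so we assume $p>2$.

### The reductive quotient

Let $V_1,\dots,V_l$ be the composition factors of $V$. Let $\mathfrak n\subset\mathfrak g$ be the ideal that acts on all of them as zero, and put $\mathfrak l=\mathfrak g/\mathfrak n$.

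The inequality $\dim V<p$ has the following consequence, which is exactly what fails in Examples 3.4 and 3.5 for the element $e$:

$$x^{[p]}=0\quad\text{whenever }x\in\mathfrak g\text{ acts nilpotently on every }V_i.\tag{$*$}$$

We use Strade's theorem [Small]. For $p>2$, a semisimple subalgebra of $\mathfrak{gl}_n$ with $n<p$ is either a direct sum of classical simple algebras, or it is the Witt algebra and $n=p-1$.

**Lemma 3.1.** We have $\mathfrak l=\mathfrak t\oplus\mathfrak s$, where $\mathfrak t$ is the center and $\mathfrak s=[\mathfrak l,\mathfrak l]$. The $p$-map is bijective on $\mathfrak t$, and $\mathfrak s$ is spanned by elements that act nilpotently on every $V_i$. Moreover, one of the following holds:

1. $\mathfrak s$ is the Lie algebra of a simply connected semisimple group, possibly trivial, for which $p$ is very good;
2. $p>3$, $\mathfrak s=W$, and $V$ is irreducible.

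*Proof.* The usual proof of Lie's theorem works in dimension less than $p$. So the solvable radical of $\mathfrak l$ acts on each $V_i$ by scalars, and it equals $\mathfrak t$. The $p$-map is injective and $p$-semilinear on $\mathfrak t$, hence bijective.

Taking traceless parts gives a faithful representation of the semisimple algebra $\mathfrak l/\mathfrak t$ on $\bigoplus V_i$. If $p=3$, this algebra is $0$ or $\mathfrak{sl}_2$. If $p>3$, Strade's theorem applies. In all cases $\mathfrak l/\mathfrak t$ is perfect. Since $\mathfrak s$ is traceless on each $V_i$, we get $\mathfrak l=\mathfrak t\oplus\mathfrak s$.

If $\mathfrak s=W$, it acts faithfully on some $V_i$. Then $\dim V_i=p-1$, so $V$ is irreducible. In the classical case, the bound $\dim\mathfrak s\le(p-1)^2$ excludes $\mathfrak{psl}_{jp}$, and it excludes $E_8$ for $p=5$. So $p$ is very good.

Finally, $\mathfrak s$ is spanned by elements $x$ such that $[h,x]=x$ for some $h\in\mathfrak s$. In the classical case, take the nilpotent elements of the root subalgebras $\mathfrak{sl}_2$. For $W$, take the $e_i$ with $i\ne0$ and the nilpotent elements of $\langle e_{-1},e_0,e_1\rangle\cong\mathfrak{sl}_2$. For such an $x$ we have $jx^j=[h,x^j]$ on $V_i$. Thus $\operatorname{tr}x^j=0$ for $1\le j<p$, and $x$ is nilpotent by Newton's identities. ∎

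### The Witt algebra

Write $W_r$ for the span of the $e_i$ with $i\ge r$. The following can also be read off from [Witt].

**Lemma 3.2.** If all linear forms on $W_0$ are sharp, then so are all linear forms on $W$.

*Proof.* Let $\chi\ne0$, and let $r\ge0$ be minimal with $\chi(W_r)=0$.

Suppose $r\le1$. Then $B_\chi$ has rank $2$, both on $W$ and on $\langle e_{-1},e_0,e_1\rangle$. Divisibility follows from (P) for $\mathfrak{sl}_2$. Inducing a one-dimensional $U_\chi(W_0)$-module gives a module of dimension $p$.

Suppose $2\le r\le p-2$. Then $W_0=e_r^\perp$, so $d(\chi)=1+d(\chi|_{W_0})$ by Lemma 2.4(1). Let $N$ be a simple $U_\chi(W_0)$-module. By Lemma 2.4(2), $W_r$ kills $N$. The element $e_{r-1}$ is invertible on $N$, because its $p$th power is $\chi(e_{r-1})^p\ne0$.

Commuting $e_r$ past the powers of $e_{-1}$ shows that $e_r$ lowers the filtration of $\operatorname{Ind}N$ by one. It acts on $O_1\otimes N$ as $-(r+1)\,\partial\otimes e_{r-1}$. By Lemma 2.2, the simple $U_\chi(W)$-modules are the modules $\operatorname{Ind}N$. Hence $\chi$ is sharp.

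Suppose $r=p-1$. The matrix of $B_\chi$ on $W_0$ vanishes for $i+j>p-2$ and has nonzero entries for $i+j=p-2$. Hence $d(\chi)=d(\chi|_{W_0})=(p-1)/2$. Restriction to $W_0$ gives divisibility. By Lemma 2.4(3), every simple module then has dimension exactly $p^{(p-1)/2}$. ∎

### The induction

*Proof of Theorem 1.4(1).* We use induction on $\dim\mathfrak g$. It suffices to consider simple modules. By $(*)$, the $p$-map vanishes on $\mathfrak n$.

**Case 1: some ideal $\mathfrak a\subset\mathfrak n$ of $\mathfrak g$ satisfies $\chi([\mathfrak a,\mathfrak a])=0$ and $\chi([\mathfrak g,\mathfrak a])\ne0$.**

The space $\mathfrak q=\mathfrak a^\perp$ is the stabilizer of $\chi|_{\mathfrak a}$. It is a restricted subalgebra of codimension $c>0$, and it contains $\mathfrak a$.

Let $N$ be a simple $U_\chi(\mathfrak q)$-module. The ideal $\mathfrak a\cap\ker\chi$ of $\mathfrak q$ contains $[\mathfrak q,\mathfrak a]$, and it kills $N$ by Lemma 2.4(2). So $\mathfrak a$ acts on $N$ by scalars. These scalars are given by $\chi$, since $a^p$ acts as $\chi(a)^p$.

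By Proposition 2.3, the simple $U_\chi(\mathfrak g)$-modules are the modules $\operatorname{Ind}N$, of dimension $p^c\dim N$. Since $d(\chi)=c+d(\chi|_{\mathfrak q})$, the induction hypothesis shows that $\chi$ is sharp.

**Case 2: there is no such ideal.**

Let $\mathfrak j$ be the largest ideal of $\mathfrak g$ contained in $\mathfrak n\cap\ker\chi$. It kills all simple $U_\chi(\mathfrak g)$-modules and lies in the radical of $B_\chi$. So we may pass to $\bar{\mathfrak g}=\mathfrak g/\mathfrak j$ and $\bar{\mathfrak n}=\mathfrak n/\mathfrak j$.

Let $\mathfrak a\subset\bar{\mathfrak n}$ be an abelian ideal of $\bar{\mathfrak g}$. By assumption, the ideal $[\bar{\mathfrak g},\mathfrak a]$ lies in $\ker\chi$, so it is zero. Then $\mathfrak a\cap\ker\chi$ is an ideal too, so it is zero. Thus $\mathfrak a$ is central of dimension at most one.

It follows that the nilpotent algebra $\bar{\mathfrak n}$ has class at most two. Otherwise, the penultimate nonzero term of its lower central series would be a noncentral abelian ideal. So either $\bar{\mathfrak n}=0$, or $\bar{\mathfrak n}=E\oplus kz$, where $kz$ is the center, $\chi(z)=1$, $E=\bar{\mathfrak n}\cap\ker\chi$, and $B_\chi$ is nondegenerate on $E$. In the first case put $E=0$ and $z=0$.

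Let $\mathfrak c=E^\perp$. This is the normalizer of the subspace $E$, so it is a restricted subalgebra. We have an orthogonal decomposition $\bar{\mathfrak g}=\mathfrak c\oplus E$, and $\mathfrak c/kz=\mathfrak l$. By Lemma 2.6, it suffices to show that $\chi|_{\mathfrak c}$ is sharp.

Let $\mathfrak r\subset\mathfrak c$ be the preimage of $\mathfrak t$. For $x\in\mathfrak r$ we have $(\operatorname{ad}x)^2=0$ on $\mathfrak c$, so $x^{[p]}$ is central in $\mathfrak c$. Since the $p$-map of $\mathfrak t$ is surjective, all of $\mathfrak r$ is central.

Next, $\mathfrak s$ lifts to a subalgebra $\tilde{\mathfrak s}\subset\mathfrak c$. This is clear if $z=0$ or $\mathfrak s=0$. Otherwise $V$ is reducible and has dimension at least $3$. So $p>3$ and we are in case (1) of Lemma 3.1. For $p>3$, the Lie algebra of a simply connected semisimple group has no nonsplit central extensions [Cent].

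By Lemma 3.1 and $(*)$, the algebra $\tilde{\mathfrak s}$ is spanned by elements with $x^{[p]}=0$. By Jacobson's formula it is therefore a restricted subalgebra. Its center is trivial, so its $p$-map is the standard one. We conclude that
$$U_\chi(\mathfrak c)=U_\chi(\tilde{\mathfrak s})\otimes U_\chi(\mathfrak r),\qquad d(\chi|_{\mathfrak c})=d(\chi|_{\tilde{\mathfrak s}}),$$
where $U_\chi(\mathfrak r)$ is commutative.

In case (1) of Lemma 3.1, we finish by (P). In case (2) we have $\mathfrak n=0$, so $W_0$ is a proper restricted subalgebra of $\mathfrak g$. We finish by the induction hypothesis and Lemma 3.2. ∎

The next consequence is deduced as in Premet's reductive case.

**Corollary 3.3.** If $\mathfrak g\subset\mathfrak{gl}_n$ is restricted and $p>n$, then $U_\chi(\mathfrak g)$ is a matrix algebra of size $p^{d(\chi)}$ over an algebra with a one-dimensional module.

*Proof.* In the regular module, each indecomposable projective occurs as often as the dimension of its simple quotient. So the regular module is a sum of $p^{d(\chi)}$ copies of one module. The module of dimension $p^{d(\chi)}$ supplies the last assertion. ∎

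### Sharpness of the bound

The following examples prove parts (2) and (3) of Theorem 1.4.

**Example 3.4.** Let $k^p$ have basis $v_i$ for $i\in\mathbf Z/p$. Put $hv_i=iv_i$ and $ev_i=v_{i+1}$, and let $z$ be the identity. These span a restricted subalgebra of $\mathfrak{gl}_p$, with $[h,e]=e$ and $e^{[p]}=z$.

Consider the one-dimensional module on which $h$ and $e$ act as $0$ and $z$ acts as $1$. Its $p$-character satisfies $\chi(e)^p=-1$. Hence $B_\chi(h,e)\neq0$, so $d(\chi)=1$ and divisibility fails.

**Example 3.5.** Let $R=k[t]/(t^{p+1})$. The Artin–Hasse exponential embeds the group of Witt vectors of length two in $R^\times$, with Lie algebra spanned by $e=t$ and $z=t^p$. The dilations $t\mapsto st$ normalize this subgroup. Together they form a connected three-dimensional group $G\subset\mathrm{GL}(R)$.

With $h=t\,\partial_t$, we again have $[h,e]=e$, $z$ central, and $e^{[p]}=z$. The same one-dimensional module has $d(\chi)=1$. The $G$-orbit of $\chi$ has dimension at least two, so the conjecture also fails if $2d(\chi)$ is replaced by the dimension of that orbit.

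## 4. The first conjecture for Lie algebras of small dimension

This section proves Theorem 1.5. Let $p>3$, and suppose that the first conjecture fails for some restricted Lie algebra. By (PS), that algebra satisfies $M>p^{d}$.

Replace it by a restrictable subquotient $\mathfrak g$ of least dimension with $M(\mathfrak g)>p^{d(\mathfrak g)}$. Fix a $p$-map and a simple module $X$ with $\dim X>p^{d(\mathfrak g)}$. Passing to a quotient does not increase $d$, so $X$ is faithful. Let $\mathfrak z$ be the center of $\mathfrak g$.

### Solvable ideals

**Lemma 4.1.** Every abelian ideal of $\mathfrak g$ is central, and $\dim\mathfrak z\le1$.

*Proof.* Let $\mathfrak a$ be an abelian ideal, and let $\lambda\in\mathfrak a^*$ be an eigenvalue of $\mathfrak a$ on $X$. Let $\mathfrak q$ be the stabilizer of $\lambda$, of codimension $c$. The $\lambda$-eigenspace contains a simple $\mathfrak q$-module $N$, and $\dim X\le p^c\dim N$. The module $N$ factors through the restrictable algebra $\bar{\mathfrak q}=\mathfrak q/\ker\lambda$.

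Suppose $c>0$, so that $\lambda\ne0$. Choose $\xi\in\bar{\mathfrak q}^*$ with $d(\xi)=d(\bar{\mathfrak q})$ and with $\xi$ nonzero on the line $\mathfrak a/\ker\lambda$. Rescale $\xi$ so that it extends $\lambda$, and extend it to $\mathfrak g$. Then $\mathfrak q=\mathfrak a^\perp$ for $B_\xi$. Lemma 2.4(1) gives $d(\mathfrak g)\ge c+d(\bar{\mathfrak q})$. By minimality, $\dim X\le p^{c+d(\bar{\mathfrak q})}\le p^{d(\mathfrak g)}$, a contradiction.

So $c=0$. The eigenspace is then a submodule, and $\mathfrak a$ acts on $X$ by scalars. The lemma follows because $X$ is faithful. ∎

**Lemma 4.2.** The algebra $\mathfrak g/\mathfrak z$ is nonzero and has no nonzero abelian ideals.

*Proof.* It is nonzero because $\dim X>1$. Suppose that $\mathfrak h\supsetneq\mathfrak z$ is an ideal with $[\mathfrak h,\mathfrak h]\subset\mathfrak z$. By Lemma 4.1, the center of $\mathfrak h$ is $\mathfrak z$. So $\mathfrak h=E\oplus kz$ is a Heisenberg algebra, with $\dim E=2m>0$, and we may assume that $z$ acts on $X$ as $1$.

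Let $\mathfrak c$ be the normalizer of the subspace $E$. It is a restricted subalgebra, and $\mathfrak g=\mathfrak c\oplus E$. Proposition 2.5 and minimality give $\dim X\le p^{m+d(\mathfrak c)}$. A generic linear form on $\mathfrak c$, extended by zero on $E$, shows that $d(\mathfrak g)\ge m+d(\mathfrak c)$. This is a contradiction. ∎

### Minimal ideals

Let $\mathfrak i$ be a minimal ideal of $\mathfrak g/\mathfrak z$. It is nonabelian, so Block's theorem [Diff] gives $\mathfrak i\cong S\otimes O_m$ with $S$ simple and $m\ge0$.

**Lemma 4.3.** The algebra $S$ is not classical.

*Proof.* Suppose that it is. For $p>3$, it has a Cartan subalgebra $\mathfrak t$ with one-dimensional root spaces $S_\alpha$, indexed by a root system $\Phi$. Distinct roots give distinct nonzero forms on $\mathfrak t$, and $[S_\alpha,S_{-\alpha}]=kh_\alpha\ne0$ (see [Sel]).

*The grading.* Let $\mathfrak h\subset\mathfrak g$ be the preimage of $\mathfrak t\otimes1$. This is a nilpotent subalgebra, and it acts trivially on $\mathfrak z$ and on $(\mathfrak g/\mathfrak z)/\mathfrak i$. Its generalized weight decomposition is therefore
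$$\mathfrak g=\mathfrak g_0\oplus\bigoplus_{\alpha\in\Phi}\mathfrak g_\alpha,\qquad \mathfrak g_\alpha\cong S_\alpha\otimes O_m .$$
This is a grading by the root lattice. Indeed, if $\alpha+\beta\notin\Phi\cup\{0\}$, then $[\mathfrak g_\alpha,\mathfrak g_\beta]$ lies in $\mathfrak z$ and has nonzero weight, so it vanishes.

The subalgebra $\mathfrak g_0$ consists exactly of the elements that preserve every weight space, so it is restricted. Let $\mathfrak n_\pm$ be the sums of the positive and negative root spaces, and let $s=\dim\mathfrak n_-$.

*The rank.* Extend forms on $\mathfrak g_0$ by zero on the root spaces. Choose $\tau\in\mathfrak t^*$ with $\tau(h_\alpha)\ne0$ for all $\alpha$, and let $\int\colon O_m\to k$ be the coefficient of the top monomial. Consider a form $\xi\in\mathfrak g_0^*$ that vanishes on $\mathfrak z$ and restricts to $\tau\otimes\int$ on $\mathfrak t\otimes O_m$. Then $B_\xi$ pairs $\mathfrak g_\alpha$ perfectly with $\mathfrak g_{-\alpha}$.

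The same is then true for generic $\xi\in\mathfrak g_0^*$. Hence $d(\mathfrak g)\ge s+d(\mathfrak g_0)$.

*The automorphisms.* Let $y\in\mathfrak g_\alpha$ and $\delta=\operatorname{ad}y$. Pairing with the coroot $\alpha^\vee$ grades $\mathfrak g$ in degrees $-3,\dots,3$, and $\delta$ has degree $2$. Thus $\delta^4=0$, and $[\delta^iu,\delta^jv]=0$ whenever $i+j\ge5$. As $p\ge5$, it follows that $\exp(t\delta)$ is an automorphism for all $t\in k$.

Take a basis $y_1,\dots,y_s$ of $\mathfrak n_-$ consisting of root vectors, and consider the map
$$k^s\times(\mathfrak g/\mathfrak n_+)^*\to\mathfrak g^*,\qquad(t,\eta)\mapsto\eta\circ\prod_i\exp(t_i\operatorname{ad}y_i).$$
Its differential at $(0,\xi)$ is surjective, because $B_\xi$ pairs $\mathfrak n_-$ perfectly with $\mathfrak n_+$. So the map is dominant.

Now Proposition 2.7 and minimality give $M(\mathfrak g)\le p^{s+d(\mathfrak g_0)}\le p^{d(\mathfrak g)}$, a contradiction. ∎

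**Lemma 4.4.** The ideal $\mathfrak i$ is not isomorphic to $W$.

*Proof.* Suppose that it is. All derivations of $W$ are inner, so $\mathfrak g/\mathfrak z$ is the direct sum of $\mathfrak i$ and its centralizer. Let $\mathfrak w$ and $\mathfrak g'$ be their preimages in $\mathfrak g$.

Since $W$ is perfect, any derivation $\mathfrak w\to\mathfrak z$ that kills $\mathfrak z$ is zero. Therefore $\mathfrak w$ is restrictable and commutes with $\mathfrak g'$. The subalgebra $\mathfrak g'$ is the centralizer of $\mathfrak w$, so it is restricted.

The module $X$ is a tensor product of simple modules over $\mathfrak w$ and $\mathfrak g'$. Lemma 2.4(3) and minimality give $\dim X\le p^{(p-1)/2+d(\mathfrak g')}$.

On the other hand, a form on $W$ that is nonzero on $e_{p-2}$ has $d=(p-1)/2$, as computed in Lemma 3.2. A generic form on $\mathfrak g$ restricts to generic forms on the commuting subalgebras $\mathfrak w$ and $\mathfrak g'$. Hence $d(\mathfrak g)\ge(p-1)/2+d(\mathfrak g')$, a contradiction. ∎

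*Proof of Theorem 1.5.* For $p>3$, every simple Lie algebra is classical, of filtered Cartan type, or of Melikyan type. This is the theorem of Block, Wilson, Strade, and Premet; see [Class].

The only nonclassical simple algebra of dimension less than $p^2-2$ is $W$. Indeed, the remaining Witt and Hamiltonian algebras have dimension at least $p^2-2$. The special, contact, and Melikyan algebras have dimension at least $p^3-1$.

Also, $W\otimes O_m$ has dimension at least $p^2$ when $m\ge1$. By Lemmas 4.3 and 4.4, the subquotient $\mathfrak i$ has the required form. ∎

## 5. Application: associative algebras

For associative algebras we can avoid Heisenberg ideals, and we no longer need $(*)$. Let $A$ be a finite-dimensional unital algebra with radical $J$. Choose a Wedderburn decomposition $A=S\oplus J$, with $S=\prod_i\operatorname{Mat}_{n_i}(k)$, and fix $\chi\in A^*$.

**Lemma 5.1.** Let $I$ be an associative ideal of $A$, and let $w\in[A,I]$. Then $w^p\in[A,I^p]+[I,I]$.

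*Proof.* By Jacobson's formula, the $p$th power map on $I$ is additive modulo $[I,I]$. Moreover, $(xu)^p-(ux)^p=[x,u(xu)^{p-1}]$. ∎

**Lemma 5.2.** Let $I\subset J$ be an associative ideal that is minimal subject to $\chi([A,I])\ne0$. Then $\chi([A,I^2])=0$ and $\chi([I,I])=0$.

*Proof.* Choose a maximal proper subideal $I'\subset I$. By minimality, $\chi(xw)=\chi(wx)$ for $x\in A$ and $w\in I'$. The bimodule $I/I'$ is simple, so $J$ kills it and $I^2\subset I'$. This proves the first claim.

Choose an $S$-bimodule complement $Y$ to $I'$ in $I$. It is spanned by elements $aub$ with $a,b\in S$, for a fixed $u=euf$ with primitive idempotents $e,f\in S$. The space $fSe$ is spanned by one element $s$, possibly zero.

Let $y=aub$ and $y'=a'ub'$, and write $fb'ae=\alpha s$ and $fba'e=\beta s$. Since $\chi$ is a trace on $I'$, we find
$$\chi(yy')=\alpha\beta\,\chi(susu)=\chi(y'y).$$
Thus $\chi([Y,Y])=0$, and hence $\chi([I,I])=0$. ∎

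*Proof of Theorem 1.6.* We prove the following by induction on $\dim A$. The form $\chi$ is sharp, and there is a form $\chi'$, agreeing with $\chi$ on $J$, such that all simple $U_\chi(A)$-modules have dimension at most $p^{d(\chi')}$. Together with (PS), this gives the theorem.

Suppose first that $\chi([A,J])=0$. By Lemma 5.1, $[A,J]$ is a restricted Lie ideal, so it kills the simple modules by Lemma 2.4(2). The quotient $A/[A,J]$ is the product of $\prod_i\mathfrak{gl}_{n_i}$ and an abelian restricted algebra. Hence $\chi$ is sharp by (P).

In this case the simple modules are quotients of baby Verma modules. So their dimension is at most $p^N$, where $N=\sum_in_i(n_i-1)/2$. Take $\chi'$ to be regular semisimple on $S$, so that $d(\chi')=N$.

Otherwise, choose $I$ as in Lemma 5.2, and put $C=I^\perp$. The identity
$$[xy,u]=[x,yu]+[y,ux]$$
shows that $C$ is a unital subalgebra. It contains $I$ and has codimension $c>0$.

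Put $\mathfrak k=[C,I]+[A,I^2]$. This is a Lie ideal of $C$, and it lies in $\ker\chi$ by Lemma 5.2. Since $[I,I]\subset[C,I]$, Lemma 5.1 shows that $w^p\in\mathfrak k$ for every $w\in[A,I]$. In particular, $\mathfrak k$ is restricted.

Let $N$ be a simple $U_\chi(C)$-module. By Lemma 2.4(2), $\mathfrak k$ kills $N$, so $I$ acts on $N$ by a character $\lambda$. For $w\in[A,I]$ we have
$$\lambda(w)^p=\lambda(w^{[p]})+\chi(w)^p=\chi(w)^p .$$
So $\lambda$ and $\chi$ agree on $[A,I]$, and Proposition 2.3 applies. The simple $U_\chi(A)$-modules are therefore the modules $\operatorname{Ind}N$. Since $d(\chi)=c+d(\chi|_C)$, the form $\chi$ is sharp.

For the upper bound, let $\chi'_C$ be the form supplied by induction. It agrees with $\chi$ on the radical of $C$, which contains $C\cap J$. So it extends to a form $\chi'$ on $A$ that agrees with $\chi$ on $J$. The orthogonal of $I$ for $B_{\chi'}$ is still $C$. Hence $d(\chi')=c+d(\chi'_C)$, as required. ∎

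**Example 5.3.** Theorem 1.6 applies to the truncated current algebras $\mathfrak{gl}_n\otimes k[t]/(t^m)$, to parabolic subalgebras of $\mathfrak{gl}_n$ and their intersections, and to centralizers of arbitrary sets of matrices. For all of these, both conjectures hold in every characteristic, and the lower bound is attained at every $p$-character.

## 6. References

[Witt] Ho-Jui Chang. Über Wittsche Lie-Ringe. Abh. Math. Sem. Univ. Hamburg 14 (1941), 151–184.

[Zas] Hans Zassenhaus. The representations of Lie algebras of prime characteristic. Proc. Glasgow Math. Assoc. 2 (1954), 1–36.

[Sel] George B. Seligman. Modular Lie algebras. Springer (1967).

[Diff] Richard E. Block. Determination of the differentiably simple rings with a minimal ideal. Annals of Mathematics 90 (1969), 433–459.

[KW] Boris Weisfeiler, Victor Kac. Irreducible representations of Lie $p$-algebras. Functional Analysis and its Applications 5 (1971), 111–117.

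[Small] Helmut Strade. Lie algebra representations of dimension $p-1$. Proc. Amer. Math. Soc. 41 (1973), 419–424.

[Cent] Wilberd van der Kallen. Infinitesimally central extensions of Chevalley groups. Lecture Notes in Mathematics 356 (1973).

[Mod] Helmut Strade, Rolf Farnsteiner. Modular Lie algebras and their representations. Marcel Dekker (1988).

[Div] Alexander Premet. Irreducible representations of Lie algebras of reductive groups and the Kac–Weisfeiler conjecture. Inventiones Mathematicae 121 (1995), 79–117.

[Env] Jacques Dixmier. Enveloping algebras. Graduate Studies in Mathematics 11 (1996).

[Assoc] Alexander Premet, Serge Skryabin. Representations of restricted Lie algebras and families of associative $L$-algebras. J. Reine Angew. Math. 507 (1999), 189–218.

[Alg] Zoltán Halasi. On the characters and commutators of finite algebra groups. Journal of Algebra 275 (2004), 481–487.

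[Class] Helmut Strade. Simple Lie algebras over fields of positive characteristic, I–III. De Gruyter (2004–2013).

[Fil] Owen Gwilliam, Dmitri Pavlov. Enhancing the filtered derived category. Journal of Pure and Applied Algebra 222 (2018), 3621–3674.

[NonRes] Lewis Topley. A non-restricted counterexample to the first Kac–Weisfeiler conjecture. arXiv:1605.06033.

[Large] Benjamin Martin, David Stewart, Lewis Topley, with an appendix by Akaki Tikaradze. A proof of the first Kac–Weisfeiler conjecture in large characteristics. arXiv:1810.12632.

[Hum] Alexander Premet, Lewis Topley. Modular representations of Lie algebras of reductive groups and Humphreys' conjecture. Advances in Mathematics 392 (2021).

[Curr] Matthew Chaffe, Lewis Topley. Modular representations of truncated current Lie algebras. Preprint (2023).
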